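\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}

\title{Sharp concentration and stability for Hardy spaces\\
on bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

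\begin{document}
\maketitle

\begin{abstract}
We prove the generalized Wehrl inequality and the Faber-Krahn inequality for the Hardy spaces of every irreducible bounded symmetric domain. The extremals are the normalized powers of the Szeg\H o kernel, and both inequalities hold with a quantitative remainder. This extends the Hardy space theorem of Kulikov, for convex functionals, from the disc to arbitrary rank. The results follow from a sharp inequality for the relative entropy of harmonic measures, which holds on every Riemannian symmetric space of noncompact type. No isoperimetric inequality is used.
\end{abstract}

\section{Introduction and main results}

Let $D\subset\C^n$ be an irreducible bounded symmetric domain of rank $r$ in its circled convex realization. Let $h(z,w)$ be its Jordan determinant, $m$ its invariant measure, and $\sigma$ the probability measure on the Shilov boundary $B$ that is invariant under the linear automorphisms of $D$. We refer to \cite{FarautKoranyi,Koranyi} for these notions. For example, $D$ may be the set of complex $r\times\ell$ matrices with $zz^*<I$, where $r\leq\ell$. Then $h(z,w)=\det(I-zw^*)$ and $B=\{zz^*=I\}$. The domains of rank one are the Euclidean balls.

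For $0<p<\infty$, the Hardy space $H^p(D)$ consists of the holomorphic functions with
\[
\norm F_{H^p}^p=\sup_{0<\rho<1}\int_B|F(\rho\zeta)|^p\dd\sigma(\zeta)<\infty.
\]
For $\norm F_{H^p}=1$, put
\begin{equation}\label{eq1.1}
u_F(z)=|F(z)|^ph(z,z)^{n/r},\qquad T_F=\sup_Du_F.
\end{equation}
One has $T_F\leq1$, with equality exactly for the unimodular multiples of the kernels
\begin{equation}\label{eq1.2}
K_w(z)=\left(\frac{h(w,w)^{1/2}}{h(z,w)}\right)^{2n/(rp)},\qquad w\in D.
\end{equation}
When $p=2$, these are the coherent states of the Hardy space and $u_F(z)=|\ip F{K_z}|^2$ is the Husimi function of $F$. The generalized Wehrl problem asks whether the kernels maximize $\int\Phi(u_F)\dd m$ for every convex $\Phi$. The Faber-Krahn problem asks for the largest value of $\int_Eu_F\dd m$ when $m(E)$ is prescribed.

Lieb \cite{Lieb} proved Wehrl's entropy conjecture for the Heisenberg group. Lieb and Solovej \cite{LiebSolovej2014} treated all convex functionals for $SU(2)$, and in \cite{LiebSolovej2021} they raised the question for $SU(1,1)$. Nicola and Tilli \cite{NicolaTilli} solved the Faber-Krahn problem in the Fock space by applying the isoperimetric inequality to level sets. Kulikov \cite{Kulikov} developed this method in the hyperbolic plane and settled the problem for the Hardy and Bergman spaces of the disc; see also Frank \cite{Frank}. Li and Su \cite{LiSu} reduced the case of the ball to the isoperimetric inequality in complex hyperbolic space, which is established in a recent preprint of Kalaj \cite{Kalaj}. Stability estimates in the Fock space and in rank one appear in \cite{FrankNicolaTilli,GGRT,GKMR,Melentijevic}.

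Much less is known for $r\geq2$. Van Haastrecht and Zhang \cite{HaastrechtZhang} proved the Wehrl inequality for holomorphic discrete series when $\Phi$ is an integer power. We know of no result for general convex $\Phi$, and of no solution of the Faber-Krahn problem, on an irreducible domain of higher rank. The level set method meets a structural obstacle there. If $t_1,\ldots,t_r$ are the singular values of $z$, then $h(z,z)=\prod(1-t_i^2)$, whereas the squared invariant gradient of $\log h(z,z)$ is proportional to $\sum t_i^2$. The gradient is therefore not of constant length on the level sets. The Cauchy-Schwarz step of the method is then strict for the kernels themselves, whatever the isoperimetric profile of $D$ may be.

Our first main result solves the generalized Wehrl problem for Hardy spaces in every rank. Call $\Phi:[0,1]\to[0,\infty)$ \emph{admissible} if it is continuous, $\Phi(0)=0$, and $t\mapsto\Phi(e^{-t})$ is convex. All continuous nonnegative convex functions with $\Phi(0)=0$ are admissible. So are the functions $\log_+(u/t)$, $0<t<1$.

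\begin{theorem}\label{Thm1.1}
Let $0<p<\infty$, and let $\Phi$ be admissible with $0<\int_D\Phi(h(z,z)^{n/r})\dd m<\infty$. There is $c=c(D,p,\Phi)>0$ such that
\begin{equation}\label{eq1.3}
\int_D\Phi(u_F)\dd m\leq\int_D\Phi\bigl(h(z,z)^{n/r}\bigr)\dd m-c\,(1-T_F)
\end{equation}
whenever $\norm F_{H^p}=1$. The two integrals are equal if and only if $F$ is a unimodular multiple of some $K_w$.
\end{theorem}

For $p=2$, the quantity $1-T_F$ is the squared distance from $F$ to the set of multiples of kernels. The theorem includes the two exceptional domains. It also solves the Faber-Krahn problem.

\begin{corollary}\label{Cor1.2}
Let $E\subset D$ satisfy $0<m(E)<\infty$, and let $E^*$ be the superlevel set of $h(z,z)$ with $m(E^*)=m(E)$. There is $c=c(D,p,m(E))>0$ such that
\begin{equation}\label{eq1.4}
\int_Eu_F\dd m\leq\int_{E^*}h(z,z)^{n/r}\dd m-c\,(1-T_F)
\end{equation}
whenever $\norm F_{H^p}=1$. The two integrals are equal if and only if, for some automorphism $g$ of $D$, the function $F$ is a unimodular multiple of $K_{g(0)}$ and $E=gE^*$ up to a null set.
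\end{corollary}

For $r\geq2$, the optimal sets $E^*$ are not geodesic balls.

The second main result, from which we deduce the first, involves no complex structure. Let $G$ be a connected semisimple Lie group with finite center and without compact factors. Let $K$ be a maximal compact subgroup, $X=G/K$ and $o=eK$. We give $X$ the metric defined by the Killing form, and write $\dd x$ and $|E|$ for its volume. Let $Q$ be a parabolic subgroup that contains no simple factor of $G$, and put $B=G/Q$. Denote by $\sigma$ the $K$-invariant probability measure on $B$. The harmonic measure of $x=go$ is $\nu_x=g_*\sigma$. For a Borel probability measure $\mu$ on $B$, define
\begin{equation}\label{eq1.5}
H_\mu(x)=\int_B\log\frac{\mathrm d\nu_x}{\mathrm d\mu}\dd\nu_x,\qquad
k=H_\sigma,\qquad T(\mu)=\sup_Xe^{-H_\mu}.
\end{equation}
Here $H_\mu(x)=\infty$ unless $\nu_x\ll\mu$. Thus $H_\mu(x)$ is the relative entropy of $\nu_x$ with respect to $\mu$. It is nonnegative and vanishes only when $\mu=\nu_x$.

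\begin{theorem}\label{Thm1.3}
Let $\Psi:[0,\infty]\to[0,\infty)$ be continuous and convex, with $\Psi(\infty)=0$ and $0<\int_X\Psi(k)\dd x<\infty$. There is $c=c(G,Q,\Psi)>0$ such that
\begin{equation}\label{eq1.6}
\int_X\Psi(H_\mu)\dd x\leq\int_X\Psi(k)\dd x-c\,\bigl(1-T(\mu)\bigr)
\end{equation}
for every probability measure $\mu$ on $B$. The two integrals are equal if and only if $\mu=\nu_y$ for some $y\in X$.
\end{theorem}

Proposition~\ref{Prop4.3} shows that the remainder has the optimal order for $\Psi(t)=(s-t)_+$. Exponential functions $\Psi$ give inequalities of Carleman type; for related inequalities on Euclidean half-spaces and balls, see \cite{ChenGuiZhang,HangWangYan}. Corollary~\ref{Cor4.4} gives a geometric form of the theorem: among subsets of $X$ of given volume, the sublevel sets of $k$ minimize the mutual information between a random point and its boundary value.

The proof rests on a second variation. We center a maximizer and sum the second variation over the logarithmic derivatives of the family $\nu_y$. This scheme is due to Frank and Lieb \cite{FrankLieb}, with a centering that goes back to Hersch \cite{Hersch}. We center by minimizing a logarithmic functional, as in the barycenter constructions of \cite{BCG,DouadyEarle}. Z.~Yang \cite{Yang} combined such a centering with the summed variation to classify the Sobolev extremals on H-type groups. Kalaj's proof \cite{Kalaj} also uses the trace of a second variation. As in \cite{Kulikov,NicolaTilli}, a constant Laplacian determines the flux through each level set.

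In our setting, the logarithmic derivatives $b_i$ have two properties that persist in every rank. The sum of their squares is constant on $B$, and the sum of the squares of their Poisson integrals is $|\nabla k|^2$. Together with the flux identity, these properties turn the summed variation into the integral of a square, which must vanish. A concentration-compactness argument \cite{Lions} provides a maximizer. An identity for the Killing form then gives nondegeneracy, and stability follows by the method of Bianchi and Egnell \cite{BianchiEgnell}.

Section~\ref{Sec2} collects the properties of harmonic measures. Section~\ref{Sec3} proves the sharp inequality and classifies its extremals. Section~\ref{Sec4} proves nondegeneracy and Theorem~\ref{Thm1.3}. Section~\ref{Sec5} treats Hardy spaces.

\section{Harmonic measures and relative entropy}\label{Sec2}

Write
\[
P(x,\theta)=\frac{\mathrm d\nu_x}{\mathrm d\sigma}(\theta),\qquad
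\cP w(x)=\int_Bw\dd\nu_x\quad(w\in L^1(\sigma)).
\]
The kernel $P$ is smooth and positive on $X\times B$. If $f$ is the density of the absolutely continuous part of $\mu$, then
\begin{equation}\label{eq2.1}
H_\mu=k-\cP(\log f),\qquad k(x)=\int_BP(x,\cdot)\log P(x,\cdot)\dd\sigma.
\end{equation}
Thus $H_\mu$ is smooth if $\log f\in L^1(\sigma)$, and is identically infinite otherwise. Moreover, $H_{g_*\mu}(gx)=H_\mu(x)$ for $g\in G$.

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. Choose a basis $(A_i)$ of $\mathfrak p$ that is orthonormal for the Killing form, and a basis $(Z_l)$ of $\mathfrak k$ that is orthonormal for its negative. For $A\in\mathfrak g$ and a function $v$ on $X$ or on $B$, let $Av$ be the derivative of $v\circ e^{tA}$ at $t=0$. Since $\cP(w\circ g)=(\cP w)\circ g$, we have $\cP(Aw)=A\cP w$ for smooth $w$. Define the moment functions
\[
b_i(\theta)=\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}\log P(e^{tA_i}o,\theta).
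\]
Because $P(o,\cdot)=1$, they satisfy
\begin{equation}\label{eq2.2}
(A_i\cP w)(o)=\int_Bb_iw\dd\sigma.
\end{equation}

\begin{lemma}\label{Lem2.1}
For $\psi\in C^1(X)$ and $v\in C^1(B)$,
\begin{equation}\label{eq2.3}
\sum_i(A_i\psi)^2-\sum_l(Z_l\psi)^2=|\nabla\psi|^2,\qquad
\sum_i(A_iv)^2-\sum_l(Z_lv)^2=0.
\end{equation}
Every Poisson integral $\cP w$ is harmonic, and there is a constant $\gamma$ such that
\begin{equation}\label{eq2.4}
\Delta k=\gamma,\qquad\sum_ib_i^2=\gamma,\qquad\sum_i(\cP b_i)^2=|\nabla k|^2.
\end{equation}
\end{lemma}
\begin{proof}
The tensor $\sum A_i\otimes A_i-\sum Z_l\otimes Z_l$ is dual to the Killing form, and hence is invariant under $G$. It is therefore enough to verify \eqref{eq2.3} at the base points. At $o$, the first identity is the definition of the metric. At $eQ$, the functional $A\mapsto Av(eQ)$ vanishes on the Lie algebra $\mathfrak q$ of $Q$. The Killing form represents it by an element of $\mathfrak q^\perp$. This space is the nilradical of $\mathfrak q$, so it lies in $\mathfrak q$ and is isotropic. The second identity follows.

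The chain rule gives $P(gx,g\theta)=P(x,\theta)P(go,g\theta)$. The functions $|\nabla_x\log P|^2$ and $\Delta_xP/P$ are consequently invariant under $G$. Since $G=KQ$, the action on $X\times B$ is transitive, and both functions are constant. Call the first constant $\gamma$. Evaluation at $o$ gives $\sum b_i^2=\gamma$. The second constant is zero, because $\int P(x,\cdot)\dd\sigma=1$. Thus Poisson integrals are harmonic, and \eqref{eq2.1} gives
\[
\Delta k=\int_B\frac{|\nabla_xP|^2}{P}\dd\sigma=\gamma.
\]
Finally, invariance of relative entropy yields
\begin{equation}\label{eq2.5}
k(e^{tA}x)=k(x)-\int_B\log P(e^{-tA}o,\theta)\dd\nu_x(\theta).
\end{equation}
Hence $A_ik=\cP b_i$. Since $Z_lk=0$, the last formula in \eqref{eq2.4} follows from \eqref{eq2.3}.
\end{proof}

Put
\[
\alpha(x,y)=\int_B\sqrt{P(x,\cdot)P(y,\cdot)}\dd\sigma.
\]
This function is invariant under the diagonal action of $G$. Part (i) of the next lemma is a form of Furstenberg's lemma \cite{Furstenberg}.

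\begin{lemma}\label{Lem2.2}
\begin{enumerate}
\item[(i)] Let $g_j\to\infty$ in $G$. After passage to a subsequence, there are closed $\sigma$-null sets $Z^-,Z^+\subset B$ with the following property. For every compact $C\subset B\setminus Z^-$ and every neighborhood $W$ of $Z^+$, one has $g_jC\subset W$ for large $j$.
\item[(ii)] $\alpha(x,y)\to0$ as $\operatorname{dist}(x,y)\to\infty$.
\item[(iii)] The point $o$ is the only critical point of $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi$ span the line $\Lambda^{\dim\mathfrak q}\mathfrak q$ in $\Lambda^{\dim\mathfrak q}\mathfrak g$, and let $V$ be the linear span of $G\xi$. The Cartan involution defines an inner product on $V$ for which $K$ acts orthogonally and $\mathfrak p$ acts symmetrically. The stabilizer of $[\xi]$ is $Q$. We may thus regard $B$ as a compact connected real-analytic submanifold of $\PP(V)$ that lies in no proper projective subspace. By analyticity, every such subspace meets $B$ in a null set. The homomorphism $G\to SL(V)$ has finite kernel, since $Q$ contains no simple factor, and closed image, since $G$ is semisimple. It is therefore proper.

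If $g_j\to\infty$, a subsequence of $g_j/\norm{g_j}$ converges to an operator $L\neq0$ with $\det L=0$. Set $Z^-=B\cap\PP(\ker L)$ and $Z^+=B\cap\PP(\operatorname{im}L)$. On compact subsets of $B\setminus Z^-$, the points $g_j\theta$ converge uniformly to $L\theta\in Z^+$. This proves (i).

Given $\varepsilon>0$, choose $C$ and $W$ in (i) with $\sigma(C)\geq1-\varepsilon$ and $\sigma(W)\leq\varepsilon$. Then $\nu_{g_jo}(W)\geq1-\varepsilon$ for large $j$. The Cauchy-Schwarz inequality on $W$ and on its complement gives $\alpha(o,g_jo)\leq2\sqrt\varepsilon$. This proves (ii).

Normalize $\norm\xi=1$. The Jacobian of $q\in Q$ at $eQ$ is
\[
|\det\operatorname{Ad}_{\mathfrak g/\mathfrak q}(q)|=|\det\operatorname{Ad}_{\mathfrak q}(q)|^{-1}=\norm{q\xi}^{-1}.
\]
Since $G=KQ$ and $K$ preserves $\sigma$, it follows that $P(go,\theta)=\norm{g^{-1}\xi_\theta}^{-1}$, where $\xi_\theta$ is a unit vector on the line $\theta$. Let $x=e^Ao$ with $0\neq A\in\mathfrak p$. As $A$ is symmetric, $\log\norm{e^{tA}\xi_\theta}$ is convex in $t$. By \eqref{eq2.5}, so is $k(e^{tA}x)$. This function vanishes at $t=-1$, and hence $Ak(x)\geq k(x)$. If $k(x)=0$, then all powers of $e^A$ preserve $\sigma$, contrary to (ii). Thus $Ak(x)>0$. The point $o$ is critical because it minimizes $k$.
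\end{proof}

Jensen's inequality gives, with $f$ as in \eqref{eq2.1},
\begin{equation}\label{eq2.6}
e^{-H_\mu(x)/2}\leq\int_B\sqrt{fP(x,\cdot)}\dd\sigma.
\end{equation}

\begin{lemma}\label{Lem2.3}
For every $s>0$ there are $N$ and $R$ such that, for each probability measure $\mu$, the set $\{H_\mu\leq s\}$ is covered by $N$ balls of radius $R$.
\end{lemma}
\begin{proof}
Fix an integer $N>2e^s$, and choose $R$ so that $\alpha(x,y)\leq1/N$ when $\operatorname{dist}(x,y)\geq R$. Suppose that the set contains points $x_1,\ldots,x_N$ at mutual distances at least $R$. By \eqref{eq2.6} and $\norm{\sqrt f}_2\leq1$,
\[
Ne^{-s/2}\leq\Bigl\lVert\sum_{i=1}^N\sqrt{P(x_i,\cdot)}\Bigr\rVert_{L^2(\sigma)}\leq\sqrt{2N},
\]
which is impossible. A maximal $R$-separated subset gives the required cover.
\end{proof}

In particular, $H_\mu$ attains its infimum, and $T(\mu)=1$ exactly when $\mu$ is a harmonic measure. For $s\in\R$, define
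\[
J_s(\mu)=\int_X(s-H_\mu)_+\dd x,\qquad S(s)=J_s(\sigma),\qquad\Omega_s=\{k<s\}.
\]
These integrals are continuous in $s$ and vanish for $s\leq0$. By Lemma~\ref{Lem2.3}, they are bounded uniformly in $\mu$ when $s$ is bounded. We have $J_s(\nu_y)=S(s)$ for every $y$. If the absolutely continuous part of $\mu$ is $af\sigma$, where $a>0$ and $\int f\dd\sigma=1$, then
\begin{equation}\label{eq2.7}
J_s(\mu)=J_{s+\log a}(f\sigma).
\end{equation}
If $\mu$ is singular, then $J_s(\mu)=0$.

\begin{lemma}\label{Lem2.4}
For $s>0$ and $0<a<1$, one has $S(s+\log a)<aS(s)$.
\end{lemma}
\begin{proof}
By \eqref{eq2.4} and Jensen's inequality, $|\nabla k|^2\leq\gamma$. Lemma~\ref{Lem2.2}(iii) shows that $\gamma>0$ and that the inequality is strict near $o$. Integration by parts gives
\[
\gamma S(s)=\int_X(s-k)_+\Delta k\dd x=\int_{\Omega_s}|\nabla k|^2\dd x<\gamma|\Omega_s|=\gamma S'(s).
\]
Hence $e^{-s}S(s)$ is strictly increasing on $[0,\infty)$. It vanishes on $(-\infty,0]$, and the claim follows.
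\end{proof}

\section{Second variation, compactness and extremals}\label{Sec3}

We first study a maximizer, assuming that one exists. In Lemmas~\ref{Lem3.1} and~\ref{Lem3.2}, we fix $s>0$ and a probability density $f$ such that $f\sigma$ maximizes $J_s$. Set
\[
u=s-H_{f\sigma},\qquad\Omega=\{u>0\},\qquad\Sigma=\{u=0,\ \nabla u\neq0\}.
\]
Since $J_s(f\sigma)\geq S(s)>0$, the function $\log f$ is integrable and $\Omega$ is nonempty and open. It is bounded by Lemma~\ref{Lem2.3}. Lemma~\ref{Lem2.1} gives $\Delta u=-\gamma$. Integrals over $\Sigma$ are taken with respect to surface measure.

\begin{lemma}\label{Lem3.1}
The hypersurface $\Sigma$ has finite area. With $N=-\nabla u/|\nabla u|$, every smooth vector field $Y$ on $X$ satisfies
\[
\int_\Omega\dv Y\dd x=\int_\Sigma\ip YN.
\]
\end{lemma}
\begin{proof}
By elliptic regularity, $u$ is real analytic. It is not constant, so its zero set has locally finite Hausdorff measure of codimension one \cite[3.4.8--3.4.10]{Federer}. Thus $\Omega$ has finite perimeter, and the Gauss-Green formula holds on its reduced boundary \cite[4.5.6, 4.5.11]{Federer}. Each point of $\Sigma$ belongs to the reduced boundary and has outer normal $N$. At a critical zero of $u$, the Hessian is nonzero because $\Delta u\neq0$. The blow-ups of $\Omega$ at that point converge in measure to $\{v:\nabla^2u(v,v)>0\}$. This set is invariant under $v\mapsto-v$ and is not a half-space. Hence the reduced boundary is exactly $\Sigma$.
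\end{proof}

\begin{lemma}\label{Lem3.2}
The maximizer satisfies
\begin{equation}\label{eq3.1}
|\Omega|\,f=\int_\Omega P(x,\cdot)\dd x.
\end{equation}
For every bounded measurable $w$ with $\int wf\dd\sigma=0$,
\begin{equation}\label{eq3.2}
\int_\Sigma\frac{(\cP w)^2}{|\nabla u|}\leq|\Omega|\int_Bw^2f\dd\sigma.
\end{equation}
\end{lemma}
\begin{proof}
For small $|\varepsilon|$, the function $f_\varepsilon=(1+\varepsilon w)f$ is a probability density, and
\[
u_\varepsilon:=s-H_{f_\varepsilon\sigma}=u+\cP\log(1+\varepsilon w).
\]
Let $Y$ be a smooth compactly supported vector field with flow $\phi_\varepsilon$. The smooth function $I(\varepsilon)=\int_{\phi_\varepsilon(\Omega)}u_\varepsilon\dd x$ satisfies
\[
I(\varepsilon)\leq J_s(f_\varepsilon\sigma)\leq J_s(f\sigma)=I(0).
\]
For $Y=0$, the equation $I'(0)=0$ says that $\int_\Omega\cP w\dd x=0$. Since $w$ is arbitrary subject to $\int wf\dd\sigma=0$, the right-hand side of \eqref{eq3.1} is a multiple of $f$. Integration over $B$ identifies the multiple.

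For general $Y$, two applications of the transport formula give
\[
I''(0)=\int_\Omega\Bigl[-\cP(w^2)+2\dv\bigl((\cP w)Y\bigr)+\dv\bigl(\dv(uY)\,Y\bigr)\Bigr]\dd x.
\]
On $\Sigma$ we have $u=0$ and $\nabla u=-|\nabla u|N$. By Lemma~\ref{Lem3.1} and \eqref{eq3.1}, the inequality $I''(0)\leq0$ becomes
\[
\int_\Sigma\bigl[2(\cP w)\ip YN-|\nabla u|\ip YN^2\bigr]\leq|\Omega|\int_Bw^2f\dd\sigma.
\]
For $\eta>0$, take $Y=-(\cP w)\nabla u/(|\nabla u|^2+\eta)$ near $\overline\Omega$. The integrand on the left is then
\[
\frac{(\cP w)^2}{|\nabla u|}\,(2\tau-\tau^2),\qquad\tau=\frac{|\nabla u|^2}{|\nabla u|^2+\eta}.
\]
Monotone convergence as $\eta\downarrow0$ proves \eqref{eq3.2}.
\end{proof}

\begin{proposition}\label{Prop3.3}
If $s>0$ and the probability measure $f\sigma$ maximizes $J_s$, then $f\sigma=\nu_y$ for some $y\in X$.
\end{proposition}
\begin{proof}
Consider the smooth function
\[
y\longmapsto\int_\Omega H_{\nu_y}(x)\dd x=\int_\Omega k\dd x-|\Omega|\int_Bf\log P(y,\cdot)\dd\sigma,
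\]
where the equality follows from \eqref{eq2.1} and \eqref{eq3.1}. By \eqref{eq2.6}, $H_{\nu_y}(x)\geq-2\log\alpha(x,y)$. Since $\Omega$ is bounded, the function tends to infinity with $y$ and has a minimum. Translate $f\sigma$, and with it $\Omega$, so that the minimum is attained at $o$. Differentiation at $o$ gives
\[
\int_Bb_if\dd\sigma=0\qquad\text{for every }i.
\]
We may therefore take $w=b_i$ in \eqref{eq3.2}. Summing over $i$ and using \eqref{eq2.4}, we obtain
\begin{equation}\label{eq3.3}
\int_\Sigma\frac{|\nabla k|^2}{|\nabla u|}\leq\gamma|\Omega|.
\end{equation}

Let $\psi=\cP(\log f)$, so that $u=s-k+\psi$. On $\Sigma$ we have $\nabla k=\nabla\psi+|\nabla u|N$, and thus
\[
\frac{|\nabla k|^2}{|\nabla u|}=|\nabla u|+2\ip{\nabla\psi}N+\frac{|\nabla\psi|^2}{|\nabla u|}.
\]
Lemma~\ref{Lem3.1} evaluates the integrals of the first two terms:
\[
\int_\Sigma|\nabla u|=-\int_\Omega\Delta u\dd x=\gamma|\Omega|,\qquad
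\int_\Sigma\ip{\nabla\psi}N=\int_\Omega\Delta\psi\dd x=0.
\]
Consequently,
\begin{equation}\label{eq3.4}
\int_\Sigma\frac{|\nabla k|^2}{|\nabla u|}=\gamma|\Omega|+\int_\Sigma\frac{|\nabla\psi|^2}{|\nabla u|}.
\end{equation}
Comparison with \eqref{eq3.3} shows that $\nabla\psi=0$ on $\Sigma$. Hence
\[
\int_\Omega|\nabla\psi|^2\dd x=\int_\Sigma\psi\ip{\nabla\psi}N=0.
\]
The harmonic function $\psi$ is analytic, so it is constant on $X$. Then $\Omega$ is a sublevel set of $k$ and is invariant under $K$. By \eqref{eq3.1}, $f$ is invariant under $K$ as well, and therefore $f=1$. Undoing the translation completes the proof.
\end{proof}

The next lemma describes the possible loss of compactness.

\begin{lemma}\label{Lem3.4}
Let $s_j\to s$, and let $\mu_j$ be probability measures on $B$. After passage to a subsequence, there are finitely many probability measures $\mu^i$, whose absolutely continuous parts have masses $a_i$, such that $\sum_ia_i\leq1$ and
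\begin{equation}\label{eq3.5}
\limsup_{j\to\infty}\int_X\min\{L,(s_j-H_{\mu_j})_+\}\dd x
\leq\sum_i\int_X\min\{L,(s-H_{\mu^i})_+\}\dd x
\end{equation}
for every $L\in(0,\infty]$.
\end{lemma}
\begin{proof}
By Lemma~\ref{Lem2.3}, the sets $\{H_{\mu_j}<s_j\}$ are covered by a fixed number of balls of fixed radius. Pass to a subsequence along which the distance between any two centers is either bounded or tends to infinity, and merge the balls at bounded distance. We obtain a fixed ball $O$ centered at $o$ and finitely many sequences $g_j^i\in G$ such that
\[
\{H_{\mu_j}<s_j\}\subset\bigcup_ig_j^iO,\qquad
(g_j^l)^{-1}g_j^i\to\infty\quad(i\neq l).
\]
We may assume that $\mu_j^i=(g_j^i)^{-1}_*\mu_j$ converges weakly to $\mu^i$. The integral on the left of \eqref{eq3.5} is at most
\[
\sum_i\int_O\min\{L,(s_j-H_{\mu_j^i})_+\}\dd x.
\]
Relative entropy is weakly lower semicontinuous \cite[Lemma~1.4.3]{DupuisEllis}, and the integrands are uniformly bounded. Fatou's lemma proves \eqref{eq3.5}.

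Apply Lemma~\ref{Lem2.2}(i) to each sequence $(g_j^l)^{-1}g_j^i$, $i\neq l$, and call the resulting sets $Z_{li}^\pm$. The set $Z_i=\bigcup_{l\neq i}(Z_{li}^-\cup Z_{il}^+)$ is closed and null. Given $\varepsilon>0$, choose open sets $U_i$ with
\[
\overline{U_i}\cap Z_i=\emptyset,\qquad\mu^i(U_i)\geq a_i-\varepsilon.
\]
For large $j$ we have $(g_j^l)^{-1}g_j^i\,\overline{U_i}\subset B\setminus\overline{U_l}$. The sets $g_j^iU_i$ are then pairwise disjoint, so $\sum_i\mu_j^i(U_i)\leq1$. Weak convergence gives $\sum_i(a_i-\varepsilon)\leq1$, and we let $\varepsilon\downarrow0$.
\end{proof}

\begin{theorem}\label{Thm3.5}
For $s>0$ and every probability measure $\mu$ on $B$, one has $J_s(\mu)\leq S(s)$. Equality holds if and only if $\mu=\nu_y$ for some $y\in X$.
\end{theorem}
\begin{proof}
Fix $\bar s>0$ and put
\[
M=\sup_{0\leq t\leq\bar s}\ \sup_\mu\ e^{-t}\bigl(J_t(\mu)-S(t)\bigr).
\]
Then $0\leq M<\infty$, and $J_t(\mu)\leq S(t)+Me^t$ for all $\mu$ and all $t\leq\bar s$. Suppose that $M>0$. Take a maximizing sequence $(s_j,\mu_j)$ with $s_j\to s$, and apply Lemma~\ref{Lem3.4} with $L=\infty$. Discard the indices with $a_i=0$. For the others, write the absolutely continuous part of $\mu^i$ as $a_if_i\sigma$ and set $t_i=s+\log a_i$. By \eqref{eq2.7} and Lemma~\ref{Lem2.4},
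\[
S(s)+Me^s\leq\sum_iJ_{t_i}(f_i\sigma)
\leq\sum_i\bigl(S(t_i)+Me^{t_i}\bigr)
\leq\sum_ia_i\bigl(S(s)+Me^s\bigr).
\]
Since $\sum a_i\leq1$, the sums are nonempty and equality holds throughout. Thus
\[
J_{t_i}(f_i\sigma)=S(t_i)+Me^{t_i}>0.
\]
It follows that $t_i>0$ and that $f_i\sigma$ maximizes $J_{t_i}$. Proposition~\ref{Prop3.3} then gives $J_{t_i}(f_i\sigma)=S(t_i)$, a contradiction. Hence $M=0$, which proves the inequality.

If equality holds, then \eqref{eq2.7} and Lemma~\ref{Lem2.4} show that $\mu$ is absolutely continuous. Proposition~\ref{Prop3.3} identifies it as a harmonic measure. The converse follows from invariance.
\end{proof}

\section{Nondegeneracy and stability}\label{Sec4}

Fix $s>0$. By Lemma~\ref{Lem2.2}(iii), $\Sigma_s=\{k=s\}$ is a smooth compact hypersurface bounding $\Omega_s$. On the real space $L^2(\sigma)$, define the bounded $K$-invariant quadratic form
\[
\cQ(v)=|\Omega_s|\int_Bv^2\dd\sigma-\int_{\Sigma_s}\frac{(\cP v)^2}{|\nabla k|}.
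\]
Since $\sigma$ maximizes $J_s$, Lemma~\ref{Lem3.2} and density show that $\cQ\geq0$ on the functions of mean zero.

\begin{lemma}\label{Lem4.1}
If $0\neq v\in L^2(\sigma)$ is orthogonal to $1$ and to every $b_i$, then $\cQ(v)>0$.
\end{lemma}
\begin{proof}
The functions of mean zero on which $\cQ$ vanishes form a closed $K$-invariant subspace. Suppose that $v$ belongs to it. Then
\[
|\Omega_s|\,v-\int_{\Sigma_s}\frac{\cP v(x)}{|\nabla k(x)|}\,P(x,\cdot)
\]
is constant on $B$, so $v$ is smooth. Differentiating along $K$, we find that $\cQ(Z_lv)=0$ for every $l$. By \eqref{eq2.2},
\[
\int_BA_iv\dd\sigma=\cP(A_iv)(o)=(A_i\cP v)(o)=0.
\]
Hence $\cQ(A_iv)\geq0$. The two identities in \eqref{eq2.3} now give
\[
0\leq\sum_i\cQ(A_iv)-\sum_l\cQ(Z_lv)=-\int_{\Sigma_s}\frac{|\nabla\cP v|^2}{|\nabla k|}.
\]
Thus $\nabla\cP v=0$ on $\Sigma_s$. As in Proposition~\ref{Prop3.3}, Green's formula and analyticity show that $\cP v$ is constant. Its value at $o$ is zero. Therefore $0=\cQ(v)=|\Omega_s|\norm v_2^2$, a contradiction.
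\end{proof}

\begin{lemma}\label{Lem4.2}
Suppose that each $H_{\mu_j}$ attains its minimum $\delta_j>0$ at $o$, and that $\delta_j\to0$. There is $v\in L^2(\sigma)$, orthogonal to $1$ and to every $b_i$, such that $\norm v_2^2\leq2$ and, along a subsequence,
\begin{equation}\label{eq4.1}
\frac{k-H_{\mu_j}}{\sqrt{\delta_j}}\longrightarrow\cP v
\qquad\text{locally uniformly on }X.
\end{equation}
\end{lemma}
\begin{proof}
Let $f_j$ be the density of the absolutely continuous part of $\mu_j$, and put $w_j=\log f_j+\delta_j$. Then
\[
k-H_{\mu_j}=\cP w_j-\delta_j.
\]
Evaluation at $o$ shows that $w_j$ has mean zero. Both $k$ and $H_{\mu_j}$ are critical at $o$, so \eqref{eq2.2} gives $\int b_iw_j\dd\sigma=0$. Since $\int f_j\dd\sigma\leq1$,
\[
\int_B(e^{w_j}-1-w_j)\dd\sigma\leq e^{\delta_j}-1.
\]
For $0<\varepsilon\leq1$, the function $e^t-1-t$ is at least $e^{-\varepsilon}t^2/2$ when $|t|\leq\varepsilon$, and at least $\varepsilon|t|/3$ when $|t|>\varepsilon$. Take $\varepsilon=\delta_j^{1/4}$. Let $w_j'$ equal $w_j$ where $|w_j|\leq\varepsilon$, and zero elsewhere. We obtain
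\[
\norm{w_j'}_2^2\leq(2+o(1))\delta_j,\qquad\norm{w_j-w_j'}_1=O(\delta_j^{3/4}).
\]
A subsequence of $w_j'/\sqrt{\delta_j}$ converges weakly in $L^2(\sigma)$ to a function $v$ with the stated norm bound and orthogonality. When $x$ ranges over a compact set, the functions $P(x,\cdot)$ form a compact subset of $C(B)$. This gives \eqref{eq4.1}.
\end{proof}

\begin{proposition}\label{Prop4.3}
For every $s>0$ there are $c_s,C_s>0$ such that
\begin{equation}\label{eq4.2}
c_s\bigl(1-T(\mu)\bigr)\leq S(s)-J_s(\mu)\leq C_s\bigl(1-T(\mu)\bigr)
\end{equation}
for every probability measure $\mu$ on $B$.
\end{proposition}
\begin{proof}
Translate $\mu$ so that $H_\mu$ attains its minimum $\delta\in[0,\infty]$ at $o$. Then $T(\mu)=e^{-\delta}$. Invariance under $K$ gives $\int_{\Omega_s}\nu_x\dd x=|\Omega_s|\sigma$. For finite $\delta$, formula \eqref{eq2.1} therefore yields
\begin{equation}\label{eq4.3}
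\int_{\Omega_s}(k-H_\mu)\dd x=-|\Omega_s|\,\delta.
\end{equation}
Since $J_s(\mu)\geq\int_{\Omega_s}(s-H_\mu)\dd x$, the deficit is at most $\min\{S(s),|\Omega_s|\delta\}$. This proves the upper bound.

If the lower bound fails, there are measures $\mu_j$, normalized in this way, with $\delta_j>0$ and
\begin{equation}\label{eq4.4}
\frac{S(s)-J_s(\mu_j)}{1-e^{-\delta_j}}\longrightarrow0.
\end{equation}
We claim that $\delta_j\to0$. Otherwise $\delta_j\geq\delta_0$ along a subsequence, with $0<\delta_0<s$. Apply Lemma~\ref{Lem3.4} with $L=s-\delta_0$. The truncation has no effect on $\mu_j$. By \eqref{eq2.7}, Theorem~\ref{Thm3.5} and Lemma~\ref{Lem2.4},
\[
S(s)\leq\sum_i\int_X\min\{L,(s-H_{\mu^i})_+\}\dd x
\leq\sum_iJ_s(\mu^i)\leq\sum_{a_i>0}S(s+\log a_i)\leq S(s).
\]
The strict inequality in Lemma~\ref{Lem2.4} forces one of the $a_i$ to equal one. By Theorem~\ref{Thm3.5}, the corresponding $\mu^i$ is a harmonic measure $\nu_y$. But then $s-H_{\mu^i}>L$ near $y$, and the second inequality is strict. This proves the claim.

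Let $f_j$ be the density of the absolutely continuous part of $\mu_j$. Inequality \eqref{eq2.6} at $o$ gives $\norm{\sqrt{f_j}-1}_2^2\leq2-2e^{-\delta_j/2}\leq\delta_j$. At a general point it then gives
\[
e^{-H_{\mu_j}(x)/2}\leq\alpha(o,x)+\sqrt{\delta_j}.
\]
Thus, for large $j$, the sets $\{H_{\mu_j}<s\}$ lie in a fixed ball $O$ containing $\overline{\Omega_s}$.

Take the subsequence and the function $v$ from Lemma~\ref{Lem4.2}. Write $u_0=s-k$ and $e_j=k-H_{\mu_j}$. By \eqref{eq4.3},
\[
S(s)-J_s(\mu_j)=|\Omega_s|\,\delta_j-\int_O\bigl[(u_0+e_j)_+-(u_0)_+-e_j\mathbf 1_{\Omega_s}\bigr]\dd x.
\]
Off $\Sigma_s$, the integrand equals $(|e_j|-|u_0|)_+$ where $u_0e_j<0$, and vanishes elsewhere. It is supported where $|u_0|\leq C\sqrt{\delta_j}$. Use $u_0/\sqrt{\delta_j}$ as the normal coordinate near $\Sigma_s$. The coarea formula and \eqref{eq4.1} give
\[
\frac{S(s)-J_s(\mu_j)}{\delta_j}\longrightarrow
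|\Omega_s|-\frac12\int_{\Sigma_s}\frac{(\cP v)^2}{|\nabla k|}
=|\Omega_s|\Bigl(1-\frac12\norm v_2^2\Bigr)+\frac12\cQ(v).
\]
The limit equals $|\Omega_s|$ if $v=0$, and it is positive by Lemma~\ref{Lem4.1} if $v\neq0$. This contradicts \eqref{eq4.4}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm1.3}]
Let $\lambda$ be the distributional second derivative of $\Psi$ on $(0,\infty)$. It is a nonzero positive measure, and
\[
\Psi(t)=\int_{(0,\infty)}(s-t)_+\dd\lambda(s),\qquad0\leq t\leq\infty.
\]
Let $c_s$ be the best constant in the lower bound of \eqref{eq4.2}. It is positive, and it is measurable in $s$ because it is an infimum of continuous functions. Tonelli's theorem gives
\[
\int_X\Psi(k)\dd x-\int_X\Psi(H_\mu)\dd x
=\int\bigl(S(s)-J_s(\mu)\bigr)\dd\lambda(s)
\geq\bigl(1-T(\mu)\bigr)\int c_s\dd\lambda(s).
\]
This proves \eqref{eq1.6}. The equality statement follows because $T(\mu)=1$ exactly for harmonic measures.
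\end{proof}

For $E\subset X$ with $0<|E|<\infty$, put
\[
\mu_E=\frac1{|E|}\int_E\nu_x\dd x,\qquad
\mathcal I(E)=\frac1{|E|}\int_EH_{\mu_E}\dd x.
\]
If $x$ is uniformly distributed in $E$ and $\theta$ has conditional law $\nu_x$, then $\mathcal I(E)$ is the mutual information of $x$ and $\theta$.

\begin{corollary}\label{Cor4.4}
If $s>0$ and $|E|=|\Omega_s|$, then $\mathcal I(E)\geq\mathcal I(\Omega_s)$. Equality holds if and only if $E=g\Omega_s$ up to a null set, for some $g\in G$.
\end{corollary}
\begin{proof}
Since $\mu_{\Omega_s}=\sigma$, Theorem~\ref{Thm3.5} gives
\[
|E|\bigl(s-\mathcal I(E)\bigr)=\int_E(s-H_{\mu_E})\dd x\leq J_s(\mu_E)\leq S(s)=|\Omega_s|\bigl(s-\mathcal I(\Omega_s)\bigr).
\]
Equality forces $\mu_E=\nu_{go}$ for some $g$, and $E=\{H_{\mu_E}<s\}=g\Omega_s$ up to a null set. The converse follows from invariance.
\end{proof}

\section{Hardy spaces}\label{Sec5}

Let $G$ be the identity component of the automorphism group of $D$. It is a noncompact simple Lie group with trivial center, and $D=G/K$ with $o=0$. We normalize $m$ to be the Riemannian volume. We use the following classical facts \cite{FarautKoranyi,Koranyi}. Each $g\in G$ extends holomorphically to a neighborhood of $\overline D$. The Shilov boundary is $B=G/Q$ for a proper parabolic subgroup $Q$. The polynomial $h$ has no zeros on $\overline D\times D$, and
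\begin{equation}\label{eq5.1}
P(w,\zeta)=\left(\frac{h(w,w)}{|h(\zeta,w)|^2}\right)^{n/r}=|K_w(\zeta)|^p.
\end{equation}

If $\varphi$ is plurisubharmonic near $\overline D$, then averaging over circles gives $\varphi(0)\leq\int_B\varphi\dd\sigma$. Composition with $G$ gives $\varphi\leq\cP(\varphi|_B)$ on $D$, with equality when $\varphi$ is pluriharmonic. Applied to $\log|h(\cdot,w)|$, this yields
\begin{equation}\label{eq5.2}
e^{-k(z)}=h(z,z)^{n/r},\qquad e^{-H_{\nu_w}}=u_{K_w}.
\end{equation}

Let $\norm F_{H^p}=1$. For almost every $\zeta\in B$, the function $t\mapsto F(t\zeta)$ belongs to the Hardy space of the disc. The one-variable theory and dominated convergence show that $F(\rho\,\cdot)$ converges to a function $F^*$, almost everywhere and in $L^p(\sigma)$, as $\rho\uparrow1$. In particular, $\mu_F=|F^*|^p\sigma$ is a probability measure. We have
\[
\log|F(\rho z)|^p\leq\int_B\log|F(\rho\zeta)|^p\dd\nu_z(\zeta).
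\]
The integrands are bounded above by $|F(\rho\zeta)|^p$, which converges in $L^1$. Fatou's lemma therefore gives $q_F:=\cP(\log|F^*|^p)-\log|F|^p\geq0$. By \eqref{eq2.1} and \eqref{eq5.2},
\begin{equation}\label{eq5.3}
u_F=\exp(-H_{\mu_F}-q_F).
\end{equation}

For $g\in G$, formulas \eqref{eq5.1} and \eqref{eq5.2} show that
\begin{equation}\label{eq5.4}
F\longmapsto K_{g(0)}\cdot(F\circ g^{-1})
\end{equation}
is an isometry of $H^p(D)$. It replaces $u_F$ by $u_F\circ g^{-1}$ and $\mu_F$ by $g_*\mu_F$. By \eqref{eq5.3} and Lemma~\ref{Lem2.3}, the supremum $T_F$ is attained and is at most one. Suppose that $T_F=1$, and use \eqref{eq5.4} to arrange $u_F(0)=1$. Then $\mu_F=\sigma$, so $|F|\leq1=|F(0)|$ and $F$ is constant. Thus $T_F=1$ exactly when $u_F=u_{K_w}$ for some $w$, that is, when $F$ is a unimodular multiple of $K_w$.

\begin{proof}[Proof of Theorem~\ref{Thm1.1}]
Put $\Psi(t)=\Phi(e^{-t})$ and $\Def(F)=\int\Psi(k)\dd m-\int\Phi(u_F)\dd m$. Theorem~\ref{Thm1.3} and \eqref{eq5.3} give
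\begin{equation}\label{eq5.5}
\Def(F)\geq c\bigl(1-T(\mu_F)\bigr)+\int_D\bigl[\Psi(H_{\mu_F})-\Psi(H_{\mu_F}+q_F)\bigr]\dd m.
\end{equation}
Both terms are nonnegative, because $\Psi$ is nonincreasing.

Suppose that \eqref{eq1.3} fails for every positive constant. Then there are normalized functions $F_j$ with $T_{F_j}<1$ and $\Def(F_j)/(1-T_{F_j})\to0$. Write $\mu_j=\mu_{F_j}$ and $q_j=q_{F_j}$. By \eqref{eq5.4}, we may assume that $H_{\mu_j}$ attains its minimum $\delta_j$ at $0$. The first term in \eqref{eq5.5} gives
\begin{equation}\label{eq5.6}
\delta_j\leq C\Def(F_j)\longrightarrow0
\end{equation}
for large $j$. If $\delta_j=0$, then $H_{\mu_j}=k$. Together with Lemma~\ref{Lem4.2}, this shows that $H_{\mu_j}\to k$ locally uniformly along a subsequence.

Choose $t_0>0$ with $\Psi(3t_0)>0$. Since $\Psi$ is convex and tends to zero, its slope on $[0,3t_0]$ is at most $-a$ for some $a>0$. For large $j$ we have $H_{\mu_j}\leq2t_0$ on $\Omega_{t_0}$. The second term in \eqref{eq5.5} then gives
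\begin{equation}\label{eq5.7}
a\int_{\Omega_{t_0}}\min\{q_j,t_0\}\dd m\leq\Def(F_j).
\end{equation}
The functions $|F_j|^p=\exp(k-H_{\mu_j}-q_j)$ are locally uniformly bounded, and they tend to one in measure on $\Omega_{t_0}$. By Montel's theorem, a subsequence of $F_j$ converges locally uniformly to a unimodular constant. Hence $F_j$ has no zeros in $\Omega_{t_0}$ for large $j$, and $q_j\to0$ uniformly there.

The metric of $D$ is K\"ahler, so pluriharmonic functions are harmonic. Thus $q_j$ is nonnegative and harmonic on $\Omega_{t_0}$. Harnack's inequality and \eqref{eq5.7} give $q_j(0)\leq C\Def(F_j)$. With \eqref{eq5.6}, we conclude that
\[
1-T_{F_j}\leq-\log u_{F_j}(0)=\delta_j+q_j(0)\leq C\Def(F_j),
\]
a contradiction. This proves \eqref{eq1.3}. If $\Def(F)=0$, then $T_F=1$ and $F$ is a unimodular multiple of a kernel. Conversely, $\Def(K_w)=0$ by invariance.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor1.2}]
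The volume $|\Omega_s|$ increases continuously from zero to infinity. By \eqref{eq5.2}, we may therefore write $E^*=\{h(z,z)^{n/r}>t\}$ with $0<t<1$. We have
\[
\int_Eu_F\dd m\leq\int_D(u_F-t)_+\dd m+t\,m(E),
\]
with equality for $F=1$ and $E=E^*$. Theorem~\ref{Thm1.1} with $\Phi(u)=(u-t)_+$ proves \eqref{eq1.4}. If the two integrals in \eqref{eq1.4} are equal, then $F$ is a unimodular multiple of some $K_{g(0)}$, and the last display is an equality. Since $\{u_F=t\}$ is null, $E$ coincides with $\{u_F>t\}=gE^*$ up to a null set. The converse follows from invariance.
\end{proof}

Two related questions are not settled here. In the disc, Kulikov's theorem for the Hardy space holds for every increasing $\Phi$. In higher rank this would amount to the inequality $|\{H_\mu<s\}|\leq|\Omega_s|$, of which Theorem~\ref{Thm3.5} is the integrated form. The second question is the analogue of Theorem~\ref{Thm1.1} for weighted Bergman norms. Our argument uses that $\sum_ib_i^2$ is constant on the set that carries the norm. The corresponding sum is not constant in the interior of $D$, so the proof does not apply to those norms.

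\end{document}
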